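\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Galois descent and the homology of fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\ext}{\mathord{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\maketitle

\section{Introduction}
\label{introduction}

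We determine the degrees in which a closed manifold of given dimension can force the fibres of its maps to have large homology. The problem comes from Gromov's work on the topology of maps \cite{G1,G2}. In its most basic form it asks whether every closed $n$-manifold can be mapped to $\R^k$, or at least to some $k$-dimensional space, so that the Betti numbers of the fibres are bounded in terms of $n$ alone. Writing $b_j$ for the dimension of the $j$th rational \v{C}ech cohomology group, our answer is this:
\begin{quote}
For all $n\geq 2$ and $m\geq 1$ there is a closed oriented $n$-manifold $M$ with the following property. If $f$ is a continuous map from $M$ to a metrisable space of dimension $k$, and $0<j<n-k$, then some connected component $F$ of some fibre of $f$ has $b_j(F)\geq m$.
\end{quote}
The proof is in \S\ref{fibre theorem}. One can take $M$ to be negatively curved. The range of degrees is optimal: we show in \S\ref{remaining degrees} that every closed $n$-manifold has a map to $\R^k$ for which all the other Betti numbers of the components of the fibres are bounded. In degree one we obtain more, namely that the restriction from $H^1(M)$ to the cohomology of some fibre has rank at least $m$. Thus the \defn{cohomological width} of closed $n$-manifolds over $\R^k$, in the sense of \cite{G2,A}, is unbounded as soon as $n\geq k+2$.

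Earlier results in this direction are of two kinds. The first rests on cup products. Gromov \cite{G2} used the fact that a product of $k+1$ classes is zero if each of them vanishes on every fibre. For instance, if $M$ is a product of $k+1$ surfaces of genus $g$ then the top class of some factor survives on some fibre, and so that fibre has $b_1\geq 2g$. This argument needs $n\geq 2k+2$, because a non-zero class of degree one is already detected by a circle. Alagalingam \cite{A} proved by a filling argument that every map from the $n$-torus to a $k$-manifold has a fibre with $b_1\geq n-k$. Here $k$ is unrestricted, but the bound can only be increased by increasing the dimension.

The second kind rests on hyperbolic geometry. Gromov \cite{G1}, and recently Avramidi and Delzant \cite{AD2}, showed that generic maps on hyperbolic manifolds of large injectivity radius have fibres which cannot be built from few cells. When the fibres are surfaces this gives large Betti numbers, but in higher dimensions a manifold which needs many cells may well be a homology sphere. To our knowledge the problem was therefore open, even for the total Betti number, whenever $k+3\leq n\leq 2k+1$. The first such case is that of maps from $5$-manifolds to the plane.

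Our examples come from number fields. The connected sum of $m$ tori has a great deal of cohomology, but it can be swept out one summand at a time, and so it has maps with simple fibres. However the free product of $m$ abelian Lie algebras has other rational forms, in which the factors are defined only over a number field and are permuted transitively by the Galois group. The cohomology of a fibre is defined over $\Q$. So if a fibre interacts with one factor then it interacts with all $m$ of them, and must be large. The algebra behind this is set out in \S\ref{twisted free products}. Its effect is that modules with fewer than $m$ relations behave as they would over a free algebra. In this respect it is a counterpart of the theorem of Avramidi and Delzant \cite{AD1} that ideals with few generators in suitable hyperbolic group rings are free, and it is close in spirit to Bergman's theory of modules over coproducts \cite{B}. We need neither result. In \S\ref{essential manifolds} we pass from the Lie algebra to a nilmanifold, and obtain $M$ from Thom's theorem on the realisation of homology classes.

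The last section, \S\ref{simply connected}, treats simply connected manifolds. The same descent, applied to complex projective spaces instead of tori, shows that their cohomological width over $\R^k$ is unbounded in dimension $2k+4$.

The results are about dimension rather than size. We give no estimate for $m$ in terms of the volume of $M$. In particular we do not decide whether maps on arithmetic hyperbolic manifolds of dimension at least four have fibres with Betti numbers proportional to the volume, a question discussed in \cite{GG}.

\section{Twisted free products}
\label{twisted free products}

\begin{convention}
Fix integers $n\geq 2$ and $m\geq 1$, and put $c=2^{n^2+2}$. Fix a number field $K$ of degree $m$, and let $E$ be its Galois closure. Vector spaces, tensor products and cohomology are over $\Q$ unless we indicate otherwise, and $V_E$ stands for $V\otimes E$. The cohomology of a space is sheaf cohomology, which for compact metrisable spaces agrees with \v{C}ech cohomology. Dimension means covering dimension.
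\end{convention}

\subsection{The Lie algebra}

Let $W$ be $K^n$, regarded as a rational vector space. Since $K_E\cong E^m$ there is a decomposition
$$
W_E=W_1\oplus\cdots\oplus W_m
$$
into subspaces of dimension $n$ over $E$, and $\Gal(E/\Q)$ permutes these transitively. The subspace $\bigoplus_i\ext^2W_i$ of $\ext^2W_E$ is Galois invariant, so it equals $R_E$ for a subspace $R\subset\ext^2W$.

\begin{definition}
The \defn{twisted free product} $L$ is the quotient of the free Lie algebra on $W$ by the ideal generated by $R$. It is graded by \defn{weight}, with $W$ in weight one. We write $U$ for its enveloping algebra and $U_{>w}$ for the part of weight greater than $w$.
\end{definition}

By construction $L_E$ is the free product of the abelian Lie algebras $W_1,\ldots,W_m$.

Let $\Lambda$ be the exterior algebra on the graded dual of $L$, with the Chevalley--Eilenberg differential. This is a direct sum of finite-dimensional complexes, one for each weight. In positive degrees the homology of a free product is the sum of the homologies of its factors. (The augmentation ideal of $U_E$ is the direct sum of the modules induced from the augmentation ideals of the factors.) Hence restriction gives isomorphisms
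\begin{equation}
\label{cohomology of L}
H^p(\Lambda)_E\cong\bigoplus_{i=1}^m\ext^pW_i^* \qquad (p\geq 1).
\end{equation}
In particular $H^n(\Lambda)\neq 0$, and $\Lambda$ is acyclic in weights greater than $n$.

\subsection{Nilpotent modules}

An $L$-module $N$, of any dimension, has \defn{height at most $w$} if $U_{>w}N=0$. It is \defn{nilpotent} if this holds for some $w$. In that case the Chevalley--Eilenberg differential is defined on $\Lambda\otimes N$, and we write $H^*(L;N)$ for the cohomology. The $1$-cocycles are the linear maps $h:L\to N$ with
$$
h([x,y])=xh(y)-yh(x).
$$
As usual these are the restrictions of the $U$-module maps $U_{>0}\to N$, and so they automatically vanish in large weights.

\begin{lemma}
\label{restriction}
If $N$ is nilpotent then the restriction map
$$
H^p(L;N)_E\to\bigoplus_{i=1}^m H^p(W_i;N_E)
$$
is surjective for $p=1$ and bijective for $p\geq 2$.
\end{lemma}
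\begin{proof}
Let $C(N)$ be the complex with $N_E$ in degree zero and $\bigoplus_i\ext^pW_i^*\otimes_EN_E$ in degree $p\geq 1$, whose differential has the Chevalley--Eilenberg differentials of the $W_i$ as its components. Restriction is a chain map $(\Lambda\otimes N)_E\to C(N)$, and both sides are exact functors of $N$. By (\ref{cohomology of L}) it is a quasi-isomorphism when $L$ acts trivially. A nilpotent module has a finite filtration with trivial quotients, so it is a quasi-isomorphism in general. Finally $H^p(C(N))\to\bigoplus_iH^p(W_i;N_E)$ is surjective for $p=1$ and bijective for $p\geq 2$.
\end{proof}

\begin{definition}
A \defn{tower} is a sequence $N_0\subset N_1\subset\cdots\subset N_c$ of $L$-modules in which $N_w$ has height at most $w$. It is \defn{integrable} if the map
$$
H^1(W_i;(N_w)_E)\to H^1(W_i;(N_{w+1})_E)
$$
is zero for every $i$ and every $w<c$.
\end{definition}

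The next lemma is the reason for twisting.

\begin{lemma}
\label{galois}
A tower is integrable if, for each $w<c$, the map
$$
\alpha:H^1(L;N_w)\to H^1(L;N_{w+1})
$$
has rank less than $m$.
\end{lemma}
\begin{proof}
Let $\alpha_i$ be the corresponding map for $W_i$. By Lemma \ref{restriction} the image of $\alpha_E$ surjects onto the direct sum of the images of the $\alpha_i$. Hence some $\alpha_i$ is zero. The tower is defined over $\Q$, so an element of the Galois group taking $W_i$ to $W_l$ gives semilinear isomorphisms which identify $\alpha_i$ with $\alpha_l$. By transitivity all the $\alpha_l$ are zero.
\end{proof}

\begin{lemma}
\label{rigidity}
In an integrable tower the map $H^p(L;N_w)\to H^p(L;N_{2w+2})$ is zero whenever $p\geq 2$ and $2w+2\leq c$.
\end{lemma}
\begin{proof}
By Lemma \ref{restriction} it is enough to prove this with $W_i$ in place of $L$. We work over $E$ and drop the subscript. Let $S$ be the symmetric algebra on $W_i$ and put
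$$
P_a=\Hom_E(S/S_{>a},N_w), \qquad (sq)(t)=q(ts),
$$
with $P_{-1}=0$. Thus $P_a$ consists of the polynomials of degree at most $a$ on $W_i$ with values in the vector space $N_w$, and $W_i$ acts by differentiation. The map $v\mapsto(t\mapsto tv)$ embeds $N_w$ as a submodule of $P_w$. Let $Q_a=N_w+P_a$ for $-1\leq a\leq w+1$, and note that $W_iQ_a\subset Q_{a-1}$ when $a\geq 0$.

We extend the identity of $Q_{-1}=N_w$ successively to module maps $g_a:Q_a\to N_{w+a+1}$. Suppose $g_{a-1}$ is given, and let $e$ run through a basis of a complement to $Q_{a-1}$ in $Q_a$. The map $x\mapsto g_{a-1}(xe)$ is a $1$-cocycle on $W_i$ with values in $N_{w+a}$. By integrability it has the form $x\mapsto xv$ with $v\in N_{w+a+1}$. Setting $g_a(e)=v$ gives the extension.

It follows that the inclusion of $N_w$ in $N_{2w+2}$ factors as
$$
N_w\to P_w\to P_{w+1}\to N_{2w+2}.
$$
The Chevalley--Eilenberg complex of $P_a$ is the complex of differential forms on $W_i$ with coefficients of degree at most $a$. So the middle map is zero on cohomology in positive degrees, by the Poincar\'e lemma for polynomial forms.
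\end{proof}

\subsection{Cofree towers}

Let $O_w$ be the dual of the finite-dimensional space $U/U_{>w}$, with the action $(uq)(v)=q(vu)$. A tower is \defn{cofree} if it is isomorphic to
$$
D\otimes O_0\subset\cdots\subset D\otimes O_c
$$
for some vector space $D$ with trivial action. The $L$-invariant elements of $D\otimes O_w=\Hom(U/U_{>w},D)$ are precisely those of $D\otimes O_0=D$.

\begin{lemma}
\label{cofree}
Every $1$-cocycle on $L$ with values in $D\otimes O_w$ is the coboundary of an element of $D\otimes O_{w+1}$. In particular cofree towers are integrable.
\end{lemma}
\begin{proof}
Regard the cocycle as a module map $h:U_{>0}\to\Hom(U/U_{>w},D)$. Define $q:U\to D$ by $q(1)=0$ and $q(u)=h(u)(1)$ for $u\in U_{>0}$. Then
$$
q(vu)=h(vu)(1)=h(u)(v)
$$
for all $u\in U_{>0}$ and $v\in U$. This shows both that $uq=h(u)$, and that $q$ vanishes on $U_{>w+1}=U_{>w}W$. The second statement follows from Lemma \ref{galois}.
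\end{proof}

\begin{proposition}
\label{few classes}
Let $J^0\to J^1\to\cdots$ be a complex of cofree towers, with differential $d$. Suppose $j\geq 1$ and $\dim H^j(J_0)<m$. Then the tower of cocycles
$$
Z_w=\ker\left(d:J^{j-1}_w\to J^j_w\right)
$$
is integrable.
\end{proposition}
\begin{proof}
Fix $w<c$ and let $h:L\to Z_w$ be a $1$-cocycle. By Lemma \ref{cofree} there is $q\in J^{j-1}_{w+1}$ with $h(x)=xq$ for all $x\in L$, and $q$ is unique modulo $J^{j-1}_0$. We have $x\,dq=dh(x)=0$. Therefore $dq$ is invariant, and so is a cocycle in $J^j_0$. In this way we obtain a linear map
$$
h\mapsto[dq]\in H^j(J_0).
$$
If $h$ is in its kernel then $dq=dq_0$ for some $q_0\in J^{j-1}_0$, and $h$ is the coboundary of $q-q_0\in Z_{w+1}$. Hence $H^1(L;Z_w)\to H^1(L;Z_{w+1})$ has rank at most $\dim H^j(J_0)$, and Lemma \ref{galois} applies.
\end{proof}

\section{Essential manifolds}
\label{essential manifolds}

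\subsection{The nilmanifold}

Let $G$ be the simply connected real Lie group with Lie algebra $(L/L_{>c})\otimes\R$. By Mal'cev's theorem \cite[Chapter II]{R} there is a cocompact lattice $\Gamma\subset G$ consisting of points with rational exponential coordinates. Put $X=\Gamma\backslash G$.

Choose a cocycle $\omega\in\Lambda$, of degree and weight $n$, whose class is non-zero. Elements of $\Lambda$ of weight at most $c$ are cochains on $L/L_{>c}$, that is left-invariant forms on $G$. So $\omega$ descends to a closed form on $X$. By (\ref{cohomology of L}) it restricts non-trivially to some $W_i$, which is an abelian subalgebra of $(L/L_{>c})_E$. Hence its class in $H^n(L/L_{>c})$ is non-zero. Nomizu's theorem \cite{N} says that invariant forms compute the real cohomology of a nilmanifold, so $\omega$ is not exact on $X$.

\begin{definition}
A closed smooth manifold $M$ is \defn{$\omega$-essential} if there is a smooth map $\varphi:M\to X$ such that $\varphi^*\omega$ is not exact.
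\end{definition}

\begin{examples}
\label{examples}
\begin{enumerate}
\item Thom \cite{T} showed that a non-zero multiple of any integral homology class is the image of the fundamental class of a closed oriented manifold. Applying this to a class in $H_n(X;\mathbb{Z})$ on which $\omega$ is non-zero, and passing to a component, gives a closed connected oriented $\omega$-essential $n$-manifold.
\item A closed oriented $n$-manifold which maps with non-zero degree to one of these is again $\omega$-essential. Ontaneda \cite{O} showed that, for any $\epsilon>0$, every closed oriented smooth manifold receives a degree one map from a closed Riemannian manifold with sectional curvatures in $[-1-\epsilon,-1]$. So there are $\omega$-essential $n$-manifolds with these curvatures.
\item Let $n=4$ and let $M_0$ be a closed oriented hyperbolic manifold whose fundamental group has finite index in the reflection group of the right-angled $120$-cell. Gaifullin \cite{Ga} showed that every integral homology class of degree four has a non-zero multiple which is the image of the fundamental class of a finite cover of $M_0$. So $M_0$ has an $\omega$-essential finite cover, whatever the value of $m$.
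\end{enumerate}
\end{examples}

\subsection{Polynomial local systems}

For $w\leq c$ consider the polynomial functions on $G$, in exponential coordinates, which have rational coefficients and weighted degree at most $w$. The Lie algebra $L$ acts on them by left-invariant vector fields, an element of weight $u$ lowering the weighted degree by $u$. The enveloping algebras of $L$ and $L/L_{>c}$ agree in weights at most $c$. So, by the Poincar\'e--Birkhoff--Witt theorem, the map
$$
q\mapsto\big(v\mapsto(vq)(1_G)\big)
$$
identifies this $L$-module with $O_w$. From now on we think of $O_w$ in this way. There are products $O_u\otimes O_w\to O_{u+w}$ for $u+w\leq c$, and $L$ acts by derivations.

Left translation by $\Gamma$ preserves each $O_w$, respects products and commutes with $L$. We therefore obtain a tower $\sh{O}_0\subset\cdots\subset\sh{O}_c$ of local systems of $L$-modules on $X$, in which $\sh{O}_0$ is the constant sheaf $\Q$. Now fix an $\omega$-essential manifold $M$ and a map $\varphi$ as in the definition. We use the same notation for the pullbacks of these local systems to $M$. Each $\Lambda\otimes\sh{O}_w$ is a complex of sheaves on $M$, and $\omega\otimes 1$ is a global cocycle in it.

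\begin{lemma}
\label{survives}
If $w\leq c-n$ then the class of $\omega\otimes 1$ in the hypercohomology group $\HH^n(M;\Lambda\otimes\sh{O}_w)$ is non-zero.
\end{lemma}
\begin{proof}
The elements of $\Lambda\otimes O_w$ of total weight at most $c$ form a $\Gamma$-invariant finite-dimensional subcomplex. Let $\sh{K}\subset\Lambda\otimes\sh{O}_w$ be the corresponding complex of local systems; it contains $\omega\otimes 1$. The stalks of the quotient have finite filtrations with graded pieces
$$
\Lambda_{>c-u}\otimes(O_u/O_{u-1}) \qquad (0\leq u\leq w),
$$
where the subscript on $\Lambda$ is the weight and $O_{-1}=0$. These are acyclic, since $L$ acts trivially on $O_u/O_{u-1}$ and $c-u\geq n$. So the inclusion of $\sh{K}$ is a quasi-isomorphism, and it suffices to show that $\omega\otimes 1$ is non-zero in $\HH^n(M;\sh{K}\otimes\R)$. This group is computed by the total complex $\Omega(M;\sh{K})$ of smooth forms with values in the flat bundles $\sh{K}^p\otimes\R$.

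Let $\widetilde{M}\to M$ be the pullback of the covering $G\to X$, let $\widetilde{\varphi}:\widetilde{M}\to G$ be the equivariant lift of $\varphi$, and put $P=\Gamma\backslash(\widetilde{M}\times G)$. An element $\lambda\otimes q$ of total weight at most $c$ defines a form $q\lambda$ on $G$, and under this correspondence the Chevalley--Eilenberg differential is the exterior derivative. Taking wedge products with forms on $\widetilde{M}$ gives a chain map $\Omega(M;\sh{K})\to\Omega(P)$. The graph of $\widetilde{\varphi}$ defines a section $M\to P$. Pulling back along it we obtain a chain map $\Omega(M;\sh{K})\to\Omega(M)$ which takes $\omega\otimes 1$ to $\varphi^*\omega$, and this is not exact.
\end{proof}

In degree one the hypothesis of Proposition \ref{few classes} can be weakened as follows.

\begin{lemma}
\label{degree one}
Let $F\subset M$ be closed, and suppose that $H^1(M)\to H^1(F)$ has rank less than $m$. Then the tower $Z_w=H^0(F;\sh{O}_w)$ is integrable.
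\end{lemma}
\begin{proof}
There is an exact sequence $0\to\Q\to\sh{O}_1\to W^*\to 0$ of local systems in which the outer terms are constant. The connecting map $W^*\to H^1(F)$ factors through $H^1(M)$, so its kernel $\Xi$ has codimension less than $m$. The annihilator $\Xi^\perp\subset W$ is thus a rational subspace of dimension less than $m$. If $(\Xi^\perp)_E$ contained a non-zero vector of one $W_i$ then, being Galois invariant, it would contain one of each, which is impossible. Hence $\Xi_E\to W_i^*$ is surjective for every $i$.

Fix $i$ and a basis $\partial_1,\ldots,\partial_n$ of $W_i$, and work over $E$. Each $\xi\in\Xi$ lifts to a section $y\in Z_1$, and $xy=\xi(x)$ for $x\in W$. So there are $y_1,\ldots,y_n\in Z_1$ with $\partial_ay_b=\delta_{ab}$. For $w<c$ and $h\in Z_w$ put
$$
I_ah=\sum_{r=0}^{w}\frac{(-1)^r}{(r+1)!}\,y_a^{r+1}\,\partial_a^rh.
$$
This lies in $Z_{w+1}$ because $\partial_a^rh\in Z_{w-r}$. We have $\partial_aI_ah=h$, and $\partial_bI_ah=I_a\partial_bh$ for $b\neq a$.

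A $1$-cocycle on $W_i$ with values in $Z_w$ is a tuple $(h_1,\ldots,h_n)$ with $\partial_ah_b=\partial_bh_a$. Suppose $h_b=0$ for all $b<a$. Then $\partial_bh_a=0$ for all $b<a$, and so subtracting the coboundary of $I_ah_a$ leaves a cocycle, still with values in $Z_w$, whose first $a$ entries vanish. After $n$ such subtractions nothing remains. So the cocycle is a coboundary in $Z_{w+1}$.
\end{proof}

\section{The Fibre Theorem}
\label{fibre theorem}

We can now prove the statement in the introduction. Given Examples \ref{examples} it is contained in the following result.

\begin{theorem}
\label{main}
Let $M$ be an $\omega$-essential manifold, and $f:M\to Y$ a continuous map to a metrisable space of dimension at most $k$. Suppose $0<j<n-k$. Then there is a connected component $F$ of a fibre of $f$ with $b_j(F)\geq m$. If $j=1$ then $F$ can be chosen so that $H^1(M)\to H^1(F)$ has rank at least $m$.
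\end{theorem}
\begin{proof}
Let $Y'$ be the quotient of $M$ whose points are the components of the fibres of $f$. It is compact and metrisable, and the induced map $Y'\to f(M)$ has zero-dimensional fibres. By Hurewicz's theorem on dimension-lowering maps \cite[\S1.12]{E} we have $\dim Y'\leq k$. Replacing $Y$ by $Y'$, we may assume that $Y$ is compact and that the fibres are non-empty and connected. Suppose that no fibre has the stated property. We will contradict Lemma \ref{survives}. Our reference for sheaf theory is \cite{Br}.

Let $\sh{G}^*$ denote the Godement resolution. It is an exact linear functor, so the $\sh{G}^*\sh{O}_w$ form a complex of sheaves of towers. By definition
$$
(\sh{G}^b\sh{F})(V)=\prod_{x\in V}(\sh{C}^b\sh{F})_x,
$$
where $\sh{C}^0\sh{F}=\sh{F}$ and $\sh{C}^{b+1}\sh{F}=\sh{G}^b\sh{F}/\sh{C}^b\sh{F}$. As $\sh{O}_w$ is locally constant of finite rank we have $\sh{C}^b\sh{O}_w=\sh{C}^b\Q\otimes\sh{O}_w$. Choose for each point of $M$ an isomorphism of the tower of stalks of the $\sh{O}_w$ with the tower of the $O_w$. These choices give isomorphisms
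\begin{equation}
\label{godement}
\sh{G}^b\sh{O}_w\cong\sh{G}^b\Q\otimes O_w
\end{equation}
of sheaves of $L$-modules. They are compatible with the inclusions as $w$ varies, although not with the differentials.

Put $\sh{J}_w=f_*\sh{G}^*\sh{O}_w$. Consider the stalk $J_w$ of this complex at a point with fibre $F$. By (\ref{godement}) each $J^b$ is a cofree tower. Since $f$ is proper, $H^*(J_w)\cong H^*(F;\sh{O}_w)$, and in particular $H^j(J_0)\cong H^j(F)$. Now let $\sh{T}_w\subset\sh{J}_w$ be the truncation
$$
\sh{J}^0_w\to\cdots\to\sh{J}^{j-2}_w\to\ker\left(\sh{J}^{j-1}_w\to\sh{J}^j_w\right),
$$
which lies in degrees $0\leq b\leq j-1$. Every stalk of every term $\sh{T}^b$ is an integrable tower. For $b<j-1$ this is Lemma \ref{cofree}. For $b=j-1$ it follows from our assumption on the fibres, by Proposition \ref{few classes} when $j>1$ and by Lemma \ref{degree one} when $j=1$.

Put $w_s=2^{s+1}-2$ for $0\leq s\leq n^2$. Then $w_0=0$, $w_{s+1}=2w_s+2$ and $w_s\leq c-n$. We refer to the passage from $w_s$ to $w_{s+1}$ as a \defn{step}. Applying Lemma \ref{rigidity} to the stalks, we see that each step induces the zero map on the cohomology sheaves $\sh{H}^p(\Lambda\otimes\sh{T}^b_w)$ with $p\geq 2$.

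Fix $b\leq j-1$ and consider the spectral sequence
$$
H^a\left(Y;\sh{H}^p(\Lambda\otimes\sh{T}^b_w)\right)\Longrightarrow\HH^{a+p}(Y;\Lambda\otimes\sh{T}^b_w).
$$
The terms with $a>k$ vanish because $\dim Y\leq k$. So at most $k+1$ terms contribute in total degree $n-b$, and for each of these
$$
p=n-b-a\geq n-(j-1)-k\geq 2.
$$
Each step is zero on these terms. Hence any $k+1$ consecutive steps induce the zero map on $\HH^{n-b}(Y;\Lambda\otimes\sh{T}^b_w)$. Filtering $\sh{T}_w$ by degree gives a natural filtration of $\HH^n(Y;\Lambda\otimes\sh{T}_w)$ whose $j$ graded pieces are subquotients of these groups. Since $j(k+1)\leq n^2$ we conclude that
\begin{equation}
\label{dies}
\HH^n(Y;\Lambda\otimes\sh{T}_0)\to\HH^n(Y;\Lambda\otimes\sh{T}_w)
\end{equation}
is zero for $w=w_{n^2}$.

The constant function $1$ is a global cocycle in $\sh{T}^0_0$, so $\omega\otimes 1$ defines a class in the source of (\ref{dies}). The natural map $f^{-1}\sh{T}_w\to\sh{G}^*\sh{O}_w$ induces a map from the target of (\ref{dies}) to
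$$
\HH^n(M;\Lambda\otimes\sh{G}^*\sh{O}_w)\cong\HH^n(M;\Lambda\otimes\sh{O}_w),
$$
and the composite takes this class to that of $\omega\otimes 1$. The latter is therefore zero, contrary to Lemma \ref{survives}.
\end{proof}

\begin{remark}
When the fibres are polyhedra, for instance when $f$ is piecewise linear or real analytic, the universal coefficient theorem gives the same lower bound for their Betti numbers over every field.
\end{remark}

\subsection{The remaining degrees}
\label{remaining degrees}

Outside the range $0<j<n-k$ general position is enough to keep the homology small.

\begin{proposition}
\label{upper bound}
For each $n$ there is a constant $C(n)$ with the following property. For every $k$, every closed smooth $n$-manifold has a piecewise linear map to $\R^k$ such that each component $F$ of each fibre satisfies $b_j(F)\leq C(n)$ for $j=0$ and for all $j\geq n-k$.
\end{proposition}
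\begin{proof}
In this proof `bounded' means bounded in terms of $n$. The manifold has a triangulation in which each vertex lies in a bounded number of simplices, see for example \cite[\S1.1]{MW}. Send the vertices to points of $\R^k$ whose coordinates are algebraically independent, and extend linearly. If $k=0$ then $F$ is a component of the manifold, and if $k\geq n$ then $F$ is a point, so suppose $0<k<n$. Simplices of dimension less than $k$ are embedded, and the others are mapped by affine submersions. Thus $\dim F\leq n-k$, and only $b_{n-k}(F)$ needs to be estimated.

Let $\Sigma$ be the intersection of $F$ with the $(k-1)$-skeleton. By general position, the images of $k+1$ pairwise disjoint simplices of this skeleton have no common point. So there are at most $k$ of its simplices such that any other which meets $F$ meets one of them. It follows that $\Sigma$ has a bounded number of points.

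By transversality $F-\Sigma$ is a manifold of dimension $n-k$. If $\Sigma$ is empty then this manifold is connected. Otherwise each of its components meets an open simplex whose closure contains a point of $\Sigma$. The number of such simplices is bounded, and each meets the fibre in a convex set. In either case $F-\Sigma$ has a bounded number of components. Each contributes at most one to the dimension of $H^{n-k}_c(F-\Sigma)$, and this group surjects onto $H^{n-k}(F)$ because $\Sigma$ is finite.
\end{proof}

\begin{corollary}
Fix $n$, $k$ and $j$. The following are equivalent:
\begin{enumerate}
\item there is a constant $C$ such that every closed smooth $n$-manifold has a continuous map to $\R^k$ for which all components of all fibres have $b_j\leq C$;
\item either $j=0$ or $j\geq n-k$.
\end{enumerate}
The total Betti numbers of the components can be bounded in this way if, and only if, $n\leq k+1$.
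\end{corollary}
\begin{proof}
Combine Proposition \ref{upper bound} with Theorem \ref{main}, in which $m$ is arbitrary.
\end{proof}

\subsection{Simply connected manifolds}
\label{simply connected}

An $\omega$-essential manifold has infinite fundamental group. To obtain simply connected examples we twist a wedge of complex projective spaces instead. For $k=1$ simply connected $6$-manifolds of large cohomological width were constructed by Gromov \cite{G2}, who also proposed the use of minimal models in such problems; see \cite{A} for an application of them to products of spheres. We use the standard results of rational homotopy theory, as in \cite{FHT}.

\begin{proposition}
For all $k\geq 0$ and $m\geq 1$ there is a closed simply connected manifold $M$ of dimension $2k+4$ with the following property. Every continuous map from $M$ to a metrisable space of dimension at most $k$ has a fibre $F$ for which $H^2(M)\to H^2(F)$ has rank at least $m$.
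\end{proposition}
\begin{proof}
Let $x$ have degree two and consider the graded $\Q$-algebra
$$
A=\Q\oplus Kx\oplus\cdots\oplus Kx^{k+2}\subset K[x]/(x^{k+3}),
$$
with zero differential. Let $\rho:\sh{M}\to A$ be its minimal model. This is a surjective quasi-isomorphism, and is bijective in degree two. There is a simply connected CW complex $B$ with minimal model $\sh{M}$. By Thom's theorem there is a closed connected oriented manifold $M$ of dimension $2k+4$, and a map $M\to B$ which is non-zero on $Kx^{k+2}$. After surgery on circles we may assume that $M$ is simply connected. The map $A\otimes\C\to H^*(M;\C)$ is induced by a map of differential graded algebras from $\sh{M}_\C=\sh{M}\otimes\C$ to the complex-valued forms $\Omega(M)$.

Let $e_1,\ldots,e_m$ be the primitive idempotents of $K\otimes\C\cong\C^m$, and put $x_i=e_ix$. We also write $x_i$ for the corresponding cocycles in $\sh{M}_\C$ and $\Omega(M)$. The powers $x_i^{k+2}$ span the top degree of $A\otimes\C$, so we may suppose that $x_1^{k+2}$ is not exact on $M$.

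Let $\Theta$ be the complex exterior algebra on generators $t_2,\ldots,t_m$ of degree one. Give $\sh{M}_\C\otimes_\C\Theta$, and $\sh{B}(V)=\Omega(V)\otimes_\C\Theta$ for open $V\subset M$, the differential with $dt_l=x_l$. There is a map of $\sh{M}_\C$-modules $\sh{M}_\C\otimes_\C\Theta\to A\otimes\C$, of degree two, which takes $1$ to $x_1$ and the other monomials in the $t_l$ to zero. It is a chain map because $x_lx_1=0$ in $A\otimes\C$ for $l\geq 2$. The kernel of $\rho$ is acyclic, so by induction on the length of the monomials it lifts to a map of differential modules with values in $\sh{M}_\C$. Extending scalars, we obtain an $\Omega(M)$-linear chain map
$$
\theta:\sh{B}(M)\to\Omega(M), \qquad \theta(1)=x_1.
$$
Since $\theta(x_1^{k+1})=x_1^{k+2}$, the cocycle $x_1^{k+1}$ is not exact in $\sh{B}(M)$.

Let $f$ be a map as in the statement, and suppose that $Kx\to H^2(F)$ fails to be injective for every fibre $F$. By continuity of \v{C}ech cohomology each point of $f(M)$ has a neighbourhood on whose preimage $V$ the form $ax$ is exact, for some non-zero $a\in K$. Write $ax=\sum a_ix_i=dh$. The $a_i$ are the conjugates of $a$, so $a_1\neq 0$ and
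$$
x_1=a_1^{-1}\,d\Big(h-\sum_{l\geq 2}a_lt_l\Big)
$$
in $\sh{B}(V)$. As $f(M)$ is compact of dimension at most $k$, the cover by these neighbourhoods has a finite refinement consisting of $k+1$ families of pairwise disjoint open sets. Hence $M$ is the union of open sets $V_0,\ldots,V_k$ such that $x_1=dh_r$ for some $h_r\in\sh{B}(V_r)$. Choose smooth functions $\chi_r$, supported in $V_r$, such that the interiors of the sets $\{\chi_r=1\}$ cover $M$. Then
$$
\prod_{r=0}^k\big(x_1-d(\chi_rh_r)\big)=0,
$$
so that $x_1^{k+1}$ is exact in $\sh{B}(M)$. This contradiction shows that $Kx\to H^2(F)$ is injective for some fibre, and $Kx$ has dimension $m$.
\end{proof}

We do not know whether $2k+4$ is the least dimension in which such simply connected manifolds exist.

\end{document}
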